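\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill\rule{2mm}{2mm}\par\medskip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\bag}{bag}

\begin{document}

\title{Tight Approximate Max-Flow Min-Cut Theorems\\ for Every Supply-Demand Pair}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study multicommodity flows with an arbitrary supply graph $G$ and an arbitrary demand graph $H$. Let $\tau$ be the largest number of disjoint connected subgraphs of $G$ such that every two are joined both by a supply edge and by a demand edge. We show that this one parameter determines two max-flow min-cut gaps of every pair $(G,H)$, up to universal constant factors. The worst-case congestion needed to route $99\%$ of the demand under the cut-condition is $\Theta(\log\tau)$, and so is the worst-case ratio of minimum multicut to maximum multiflow. For routing all of $k$ demands, we show that the flow-cut gap lies between $\Omega(\log\tau)$ and $\mathcal{O}(\sqrt{\log\tau\log k})$. The main tool is a random partition that separates all distant demand pairs and loses only $\mathcal{O}(\log\tau)$, however large the clique minors of $G$ are.
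\end{abstract}

\section{Introduction}
A multicommodity flow instance consists of a supply graph $G$ with capacities and a demand graph $H$, whose edges say which pairs of vertices must exchange flow. The demands can be routed only if no cut separates more demand than it has capacity. This is the \textbf{cut-condition}. A basic question is how far it is from being sufficient, and which features of $G$ and $H$ decide this.

The condition is sufficient when $G$ is planar and the terminals lie on one face \cite{OS}, when $G+H$ has no $K_5$ minor \cite{Sey}, and more generally when $G+H$, with the demand edges odd, has no odd $K_5$ minor \cite{Gue}. In general the capacities must be multiplied by some factor, the flow-cut gap. With $k$ demands the gap is $\mathcal{O}(\log k)$ \cite{LLR,AR}, and $k$ may be replaced by the size of a vertex cover of $H$ \cite{Gun}. Expanders show that these bounds are tight \cite{LR}. Gupta, Newman, Rabinovich and Sinclair (GNRS) \cite{GNRS} conjectured that the gap is bounded whenever $G$ excludes a fixed minor. The bound $\mathcal{O}(\sqrt{\log k})$ is known for such graphs \cite{Rao,KLMN}. Kumar \cite{Kum} proved a constant bound for planar graphs in which each demand has its two ends on a common face. Recent preprints of OpenAI prove the conjecture for planar graphs \cite{OAp} and for graphs of bounded treewidth \cite{OAt}.

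The maximization version has a parallel history. Here one compares the largest total flow between the demand pairs with the cheapest multicut, that is, the cheapest edge set separating all the pairs. The ratio is $\mathcal{O}(\log k)$ \cite{GVY}. It is bounded when $G$ has no $K_r$ minor \cite{KPR,TV}, and a long sequence of improvements ended with the optimal bound $\mathcal{O}(\log r)$ of Conroy and Filtser \cite{CF}.

Each of these theorems gives a sufficient condition for a small gap, by restricting $G$, or $H$, or the way $H$ sits in $G$. In this paper we give a condition that is both necessary and sufficient, for the multicut problem and for routing all but a small fraction of the demand. The only obstruction is a clique minor of $G$ that carries a demand between every two of its branch sets, and both gaps are proportional to the logarithm of the order of the largest such minor (Theorems \ref{thm:most} and \ref{thm:multicut}).

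\section{Definitions and Preliminaries}
A \textbf{pair} consists of a connected simple graph $G=(V,E)$ and a simple graph $H=(V,D)$ with $k=|D|\ge1$. An instance on the pair is given by capacities $c:E\to\mathbb{R}_{\ge0}$ and demands $d:D\to\mathbb{R}_{\ge0}$. It satisfies the cut-condition if, for every $S\subseteq V$, the demands with exactly one end in $S$ sum to at most the capacity of the edges with exactly one end in $S$. All flows are fractional. A flow has \textbf{congestion} $\lambda$ if it respects the capacities $\lambda c$.

For $0\le\varepsilon<1$, let $\alpha_\varepsilon(G,H)$ be the least $\lambda$ with the following property. Every instance satisfying the cut-condition has a flow of congestion $\lambda$ that sends at most $d(xy)$ between $x$ and $y$ for each $xy\in D$, and at least $(1-\varepsilon)\sum_{xy\in D}d(xy)$ in total. Thus $\alpha_0(G,H)$ is the usual \textbf{flow-cut gap} of the pair.

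The \textbf{multicut gap} $\gamma(G,H)$ is the least $\gamma$ such that, for all capacities and all $D'\subseteq D$, the minimum capacity of an edge set separating every pair of $D'$ is at most $\gamma$ times the maximum total flow between the pairs of $D'$.

\subsection{Demand Cliques}
A \textbf{demand clique} of order $t$ is a family of disjoint sets $B_1,\dots,B_t\subseteq V$, each inducing a connected subgraph of $G$, such that every two are joined by an edge of $G$ and by an edge of $H$. Let $\tau=\tau(G,H)$ be the largest order of a demand clique. Splitting a path between the ends of a demand shows that $\tau\ge2$.

A minor of a pair is obtained by contracting supply edges and deleting edges or vertices. Such minors were used in \cite{CSW,CFW} to study when the cut-condition is exactly sufficient in series-parallel graphs. In this language, $\tau$ is the largest $t$ such that $(K_t,K_t)$ is a minor of $(G,H)$.

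We have $\tau<r$ if $G$ has no $K_r$ minor, and also if $G+H$ has no odd $K_r$ minor. We have $\tau\le r+1$ if $H$ has a vertex cover of size $r$. But $\tau$ can be small for none of these reasons. Take a planar graph, and for each of its edges $uv$ attach an arbitrary graph at $u$ and $v$. Let the demands be all pairs of vertices except those with both ends in the interior of the same attached graph. If a branch set of a demand clique lies in such an interior, every other branch set contains $u$ or $v$. Otherwise the branch sets give a clique minor of the planar graph. Hence $\tau\le4$.

\subsection{Lengths, Duality and Embeddings}
Given lengths $\ell:E\to\mathbb{R}_{\ge0}$, we write $\dist$ for the shortest-path distance in $G$, $B(v,r)$ for the closed ball, and $c\cdot\ell=\sum_e c(e)\ell(e)$. We use three standard facts. The first two are linear programming duality. The third holds because every finite Euclidean metric is a non-negative combination of cut metrics (see \cite{LLR}).

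\begin{lemma}\label{lem:dual}
\begin{enumerate}
\item The maximum total flow between the pairs of $D'$ is the minimum of $c\cdot\ell$ over the lengths with $\dist(x,y)\ge1$ for all $xy\in D'$.
\item A $(1-\varepsilon)$-fraction of the total demand can be routed with congestion $\lambda$ if, for all $\ell$,
\[
\sum_{xy\in D}d(xy)\min\{1,\dist(x,y)\}\le\lambda\,c\cdot\ell+\varepsilon\sum_{xy\in D}d(xy).
\]
\item If the cut-condition holds, then every map $z$ from $V$ to a Hilbert space satisfies
\[
\sum_{xy\in D}d(xy)\|z(x)-z(y)\|\le\sum_{uv\in E}c(uv)\|z(u)-z(v)\|.
\]
\end{enumerate}
\end{lemma}

\section{Our Contribution}
All implied constants below are universal. The lower bounds hold for each individual pair, and not only for the worst pair with a given value of $\tau$.

\begin{theorem}\label{thm:most}
For every pair $(G,H)$ and every $0<\varepsilon\le1/2$,
\[
\Omega(\log\tau)\le\alpha_\varepsilon(G,H)\le\mathcal{O}\big(\log\tau\cdot\sqrt{\log(1/\varepsilon)}\big).
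\]
In particular, $\alpha_\varepsilon(G,H)$ has order $\log\tau$ for each fixed $\varepsilon$.
\end{theorem}

\begin{theorem}\label{thm:multicut}
For every pair $(G,H)$ we have $\gamma(G,H)=\Theta(\log\tau)$. A multicut whose expected capacity meets the upper bound can be found in randomized polynomial time.
\end{theorem}

\begin{theorem}\label{thm:all}
For every pair $(G,H)$ with $k$ demands,
\[
\Omega(\log\tau)\le\alpha_0(G,H)\le\mathcal{O}\big(\sqrt{\log\tau\cdot\log 2k}\big).
\]
\end{theorem}

These theorems have three immediate consequences.
\begin{itemize}
\item Every pair is a minor of some $(K_t,K_t)$. So on a minor-closed class of pairs, $\gamma$ and $\alpha_\varepsilon$ (for fixed $0<\varepsilon\le1/2$) are bounded if and only if the class omits some pair. This is the dichotomy predicted by the GNRS conjecture, for these two gaps and for pairs in place of graphs.
\item Every pair satisfies $\gamma(G,H)=\mathcal{O}(\alpha_0(G,H))$. So any bound on the flow-cut gap of a pair transfers to multicuts with constant loss.
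\item A family of pairs attains the general bound $\alpha_0=\Theta(\log k)$ if and only if $\tau\ge k^{\Omega(1)}$.
\end{itemize}
We do not prove a bound on $\alpha_0$ in terms of $\tau$ alone. Such a bound would contain the full GNRS conjecture as the case where $H$ is complete.

All the upper bounds come from the following statement about lengths.

\begin{theorem}\label{thm:partition}
For every pair there is a number $\beta=\mathcal{O}(\log\tau)$, with $\beta\ge6$, such that for all lengths $\ell$ and all $\Delta>0$ there is a random partition of $V$ with these properties.
\begin{enumerate}
\item The ends of every demand $xy$ with $\dist(x,y)\ge\Delta$ lie in different classes.
\item For all $v$ and $r$, the ball $B(v,r)$ meets more than one class with probability at most $\beta r/\Delta$.
\end{enumerate}
\end{theorem}

The classes cannot be required to have small diameter, since $G$ may contain large expanders. The proof must find the regions of $G$ that the demands do not see, and leave them uncut.

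We start from the cop decomposition of Andreae \cite{And} and Abraham et al.\ \cite{AGGNT}. It repeatedly removes a tree adjacent to all earlier pieces that border the current component. In a minor-free graph the number of bordering pieces stays bounded, because they form a clique minor. In our setting it can grow without limit. Our main new ingredient, in Section \ref{sec:core}, is a step that brings this number down again. When it is large, we remove a few vertices and a \emph{core}. The core may have any diameter, but every demand that remains in its component reaches it through a single vertex. It can therefore serve as the center of a cluster.

In Section \ref{sec:decomp} we combine this step with the buffers of Chang et al.\ \cite{CCLMST}. In Sections \ref{sec:cover} and \ref{sec:partition} we follow the plan of Conroy and Filtser \cite{CF}: we build a cover of polynomial overlap by induction on the width of a subtree, and turn it into a random partition with logarithmic loss. We give full proofs of these steps. Section \ref{sec:final} derives Theorems \ref{thm:most}--\ref{thm:all}.

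\section{Demands Linked to a Set of Roots}\label{sec:core}
In this section $J$ is a graph, $A\subseteq V(J)$ is a set of roots, and $\mathcal{D}$ is a set of two-element subsets of $V(J)\setminus A$. A set $S$ is \textbf{linked} if there are $|S|$ vertex-disjoint paths from $S$ to $A$.

\begin{lemma}\label{lem:hit}
Suppose that no $m$ disjoint members of $\mathcal{D}$ have a linked union. Then there is a set $W$ of at most $4m^2$ vertices such that no member of $\mathcal{D}$ has two disjoint paths to $A$ in $J-W$.
\end{lemma}
\begin{proof}
Take a maximal family of disjoint members of $\mathcal{D}$ whose union $S$ is linked, and let $p=|S|\le2m-2$. By a separation we mean a pair $(L,R)$ with $L\cup R=V(J)$, $S\subseteq L$, $A\subseteq R$, and no edge between $L\setminus R$ and $R\setminus L$. Its order is $|L\cap R|$. Every path from $L$ to $A$ meets $L\cap R$, so the order is at least $p$. The meet $(L\cap L',R\cup R')$ and the join $(L\cup L',R\cap R')$ of two separations are separations, and their orders add up to $|L\cap R|+|L'\cap R'|$.

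The separation $(S,V(J))$ has order $p$. Choose a separation $(L_0,R_0)$ of order $p$ with $R_0$ inclusion-wise minimal, and put $W_0=L_0\cap R_0$.

For each $e\in\mathcal{D}$ there is a separation of order at most $p+1$ whose left side contains $e$. If $e$ meets $S$, take $(S\cup e,V(J))$. Otherwise $S\cup e$ is not linked, and Menger's theorem applies. Let $(L_e,R_e)$ be its join with $(L_0,R_0)$. The meet has order at least $p$, so $(L_e,R_e)$ has order at most $p+1$. Also $e\cup L_0\subseteq L_e$ and $R_e\subseteq R_0$.

Fix $u\in W_0$. If two separations of order at most $p+1$ have their right sides inside $R_0\setminus\{u\}$, then so does their meet. By the choice of $R_0$ the meet has order at least $p+1$, and so the join has order at most $p+1$. Hence the join $(L^u,R^u)$ of all the $(L_e,R_e)$ with $u\notin R_e$, if there are any, has order at most $p+1$. Let $W$ be the union of $W_0$ and all the sets $L^u\cap R^u$. Then $|W|\le p+p(p+1)\le4m^2$.

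Consider $e\in\mathcal{D}$. If some $u\in W_0$ is not in $R_e$, then $e\subseteq L^u$, and every path from $e$ to $A$ meets $W$. Otherwise $W_0\subseteq L_e\cap R_e$, so $L_e\cap R_e$ has at most one vertex outside $W$. Every path from $e$ to $A$ in $J-W$ uses that vertex.
\end{proof}

We next look at the block of $J-W$ that holds the roots. The idea of deleting a few vertices and then describing one block also appears in the theory of odd minors \cite{GGRSV}.

\begin{lemma}\label{lem:core}
Under the hypothesis of Lemma \ref{lem:hit} there are sets $W\subseteq V(J)$ and $F\subseteq V(J)\setminus(A\cup W)$, with $|W|\le4m^2$, such that the following hold.
\begin{enumerate}
\item Every component of $J-(A\cup W\cup F)$ has at most one neighbor outside $W$.
\item Let $C'$ be a component of $J-(A\cup W)$ that meets $F$. Then $F\cap C'$ is connected. Moreover, for every $\{x,y\}\in\mathcal{D}$ contained in $C'$, one vertex lies on all paths in $C'$ from $x$ to $F$ and on all paths in $C'$ from $y$ to $F$.
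\end{enumerate}
\end{lemma}
\begin{proof}
Take $W$ from Lemma \ref{lem:hit}. Add to $J-W$ two new vertices $o,o'$, adjacent to each other and to all of $A\setminus W$. Let $B$ be the vertex set of the block containing the edge $oo'$. It contains $A\setminus W$. Put $F=B\setminus(A\cup\{o,o'\})$.

A component of the complement of a block has at most one neighbor in the block. This proves the first part. A simple path between two vertices of a block stays in the block, so $F\cap C'$ is connected.

For $x\in C'$, all paths from $x$ to $B$ first meet $B$ in the same vertex $\pi(x)$, and $\pi(x)\in F\cap C'$. Suppose $\{x,y\}\in\mathcal{D}$ lies in $C'$ and $\pi(x)\ne\pi(y)$. The paths from $x$ to $\pi(x)$ and from $y$ to $\pi(y)$ are then disjoint. The block is 2-connected, so it contains two disjoint paths from $\{\pi(x),\pi(y)\}$ to $\{o,o'\}$. Each meets $A\setminus W$ before it reaches $o$ or $o'$. This gives two disjoint paths from $\{x,y\}$ to $A$ in $J-W$, a contradiction. So $\pi(x)=\pi(y)$ is the required vertex.
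\end{proof}

\section{Decomposing the Supply Graph}\label{sec:decomp}
Fix lengths $\ell$ and a number $\rho>0$. Put
\[
m=\binom{\tau+1}{2},\qquad q=4m^2+2m+1,\qquad w=q+4m^2+1=\mathcal{O}(\tau^4).
\]
We will partition $V$ into \textbf{parts} and arrange them as the nodes of a rooted tree $\mathcal{T}$. Each node counts as its own ancestor and descendant. We write $\dom(X)$ for the union of the descendants of a part $X$. Each part $X$ will have a family of subsets called its \textbf{centers}. A vertex is \textbf{near} a center of $X$ if a path of length at most $6\rho$ in $G[\dom(X)]$ joins it to that center.

\begin{theorem}\label{thm:decomp}
The parts, the tree, the centers and sets $\bag(X)$ can be chosen so that the following hold for every part $X$.
\begin{enumerate}
\item[(D1)] $\bag(X)$ consists of at most $w$ ancestors of $X$ and contains $X$. If $X'$ is the parent of $X$, then $\bag(X)\setminus\{X\}\subseteq\bag(X')$. Every vertex outside $\dom(X)$ with a neighbor in $\dom(X)$ lies in a part of $\bag(X)$.
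\item[(D2)] If $Y$ is an ancestor of $X$ and $Y\notin\bag(X)$, then every path in $G[\dom(Y)]$ from $\dom(X)$ to $Y$ is longer than $\rho/w$.
\item[(D3)] Every vertex of $X$ is within distance $2\rho$ in $G[X]$ of a center of $X$. Every vertex of $G$ is near at most $13w$ centers of $X$.
\item[(D4)] If both ends of a demand $xy$ are near the same center of $X$, then $\dist(x,y)\le12\rho$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use a recursive procedure. A call receives a component $C$ of the graph induced by the unassigned vertices, and a list $\Lambda$ of parts, oldest first, that includes every part with a neighbor in $C$. The first call has $C=V$ and an empty list.

To \emph{create} a part $X$ from a connected set, called its \textbf{seed}, we assign that set to $X$, append $X$ to the list, and let $\bag(X)$ be the resulting list. The parent of $X$ is the part created most recently before it on this branch of the recursion. A part may gain vertices later, but it never loses any. Each call performs the first of the following steps that applies.

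\medskip\noindent\textbf{Drop step.} Suppose some $Y\in\Lambda$ has no neighbor in $C$. Consider $G[C]$ together with the edges from $C$ to the parts that come after $Y$ in $\Lambda$. In this graph take a shortest-path forest rooted at the vertices of those parts. Add every vertex of $C$ within distance $\rho/w$ of its root to the part containing that root. Remove $Y$ from the list, and recurse on the components of the rest of $C$.

\medskip\noindent\textbf{Tree step.} Suppose $|\Lambda|<q$. Choose $o\in C$. For each $Y\in\Lambda$ take a shortest path in $G[C]$ from $o$ to a neighbor of $Y$. Create a part whose seed is the union of $\{o\}$ and these paths. Recurse on the components of the rest of $C$.

\medskip\noindent\textbf{Core step.} Otherwise form $J$ from $G[C]$ by adding, for each $Y\in\Lambda$, a root adjacent to the neighbors of $Y$ in $C$. Let $\mathcal{D}$ be the set of demands with both ends in $C$. Take $W$ and $F$ from Lemma \ref{lem:core}. Create, one after another, a part from each single vertex of $W\cap C$. Now treat each component $C'$ of $G[C\setminus W]$ as a separate branch. Create a part with seed $F\cap C'$ if this set is nonempty; we call this seed a \textbf{core}. Recurse on the components of $G[C'\setminus F]$.

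\medskip
Every part is connected at all times, and the requirement on $\Lambda$ is maintained. We must check that Lemma \ref{lem:core} applies.

\begin{claim}\label{clm:valid}
In every core step, no $m$ disjoint members of $\mathcal{D}$ have a linked union. The list never has more than $w$ entries, and the procedure terminates.
\end{claim}
\begin{proof}
We argue by induction along a branch. By the first part of Lemma \ref{lem:core}, each component passed on by a core step is adjacent to at most $4m^2+1$ parts. A drop step does not increase the number of adjacent parts. So when the next part is created, the list has shrunk to at most $4m^2+1<q$ entries. After that it grows one entry at a time, until the next core step.

Call a listed part \emph{fresh} if it was created by a tree step and no core step has occurred on the branch since then. We have shown that at a core step $|\Lambda|=q$, and at least $2m$ listed parts are fresh. A fresh part is adjacent to every part that precedes it in the list, and the fresh parts come last. So each fresh part is adjacent to every other listed part.

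Suppose $m$ disjoint demands in $C$ have a linked union. Stopping each path at its first root, we obtain disjoint paths in $C$ from their $2m$ ends to neighbors of $2m$ distinct listed parts. Merge each path with its part. If $j$ of these parts are not fresh, then at least $j$ fresh parts are unused; merge a different one into each of these $j$ sets. We now have $2m$ disjoint connected sets, each containing one end of a demand and one fresh part. They are therefore pairwise adjacent.

Index the $m$ demands by the pairs $\{i,i'\}\subseteq\{1,\dots,\tau+1\}$. For the demand with index $\{i,i'\}$, put the set containing one end into $B_i$ and the set containing the other end into $B_{i'}$. Then $B_1,\dots,B_{\tau+1}$ is a demand clique, contrary to the definition of $\tau$.

A core step appends at most $4m^2+1$ parts on any branch, so the list has at most $w$ entries. It also assigns at least one vertex, since $C$ is adjacent to $q$ parts and the components passed on are adjacent to fewer. Thus every step shrinks $C$, or keeps $C$ and shortens the list.
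\end{proof}

\emph{Proof of (D1).} Only the last assertion needs an argument. Let $U$ be the set of unassigned vertices of the current branch just before $X$ is created. Then $\dom(X)\subseteq U$, and all neighbors of $U$ lie in parts of $\bag(X)$. Every vertex of $U$ is eventually assigned to a descendant of $X$ or, in a drop step, to a part of $\bag(X)$. The assertion follows.

\emph{Proof of (D2).} The part $Y$ was removed from the list by a drop step, in a call $(C,\Lambda)$ on the branch leading to $X$. Then $\dom(X)\subseteq C$, and $Y$ never receives a vertex of $C$. Follow a path in $G[\dom(Y)]$ from $v\in\dom(X)$ to $Y$ until its first vertex outside $C$. At the time of the drop step this vertex belonged to some $Y'\in\Lambda$, and $Y'\neq Y$ because $Y$ had no neighbor in $C$. Since the vertex lies in $\dom(Y)$, the part $Y'$ comes after $Y$ in $\Lambda$. If the path had length at most $\rho/w$, the drop step would have assigned $v$ to a listed part. It did not.

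\emph{Proof of (D3).} A part $X$ grows only when a part preceding it in the list is dropped. This happens fewer than $w$ times on any branch. Each time, every new vertex is joined within $X$, by a path of length at most $\rho/w$, to a neighbor of the current component. That neighbor is in the seed or was added earlier on the same branch. Hence every vertex of $X$ is within distance $\rho$ of the seed in $G[X]$.

If the seed is a single vertex or a core, let the whole seed be the only center. Otherwise the seed is a union of at most $w$ shortest paths of a graph $G[C]$ with $\dom(X)\subseteq C$. On each path choose a maximal set of vertices at pairwise distance more than $\rho$ along the path, and make each chosen vertex a center. The first assertion of (D3) follows. Two centers on one path that are near the same vertex are within $12\rho$ of each other in $G[C]$, and hence along the path. So a vertex is near at most $13$ centers of each path.

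\emph{Proof of (D4).} If the center is a single vertex, this is the triangle inequality. If it is a core $F\cap C'$, then $\dom(X)\subseteq C'$. By the second part of Lemma \ref{lem:core}, the two paths of length at most $6\rho$ from $x$ and $y$ to the core have a vertex in common.
\end{proof}

\section{A Sparse Cover}\label{sec:cover}
\begin{theorem}\label{thm:cover}
For all $\ell$ and $\rho>0$ there is a family of subsets of $V$, called clusters, such that:
\begin{enumerate}
\item every ball of radius $\rho$ is contained in a cluster;
\item if a cluster contains both ends of a demand $xy$, then $\dist(x,y)\le12\rho$;
\item every vertex lies in at most $s=78w^4$ clusters.
\end{enumerate}
\end{theorem}
\begin{proof}
Take the decomposition of Theorem \ref{thm:decomp}. In this proof a ball means a ball of radius $\rho$. Any two vertices of a ball are joined inside it by a path of length at most $2\rho$. The \textbf{top} of a ball $Q$ is a part $X$ of least depth that meets $Q$. Since $Q$ is connected, (D1) gives $Q\subseteq\dom(X)$, so the top is unique.

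We will assign each ball to a center that all its vertices are near. The cluster of a center is the union of the balls assigned to it. The first property is then clear, and the second follows from (D4).

The assignment is recursive. A call receives a connected subtree $\mathcal{S}$ of $\mathcal{T}$ and a family of balls with tops in $\mathcal{S}$. The first call receives $\mathcal{T}$ and all balls. The \emph{width} of $\mathcal{S}$ is the maximum of $|\bag(X)\cap\mathcal{S}|$ over $X\in\mathcal{S}$.

The call chooses \textbf{leaders} from the root of $\mathcal{S}$ downwards. The root is a leader. Any other part $X\in\mathcal{S}$ becomes a leader if
\[
\bag(X)\cap\bag(X')\cap\mathcal{S}=\emptyset,
\]
where $X'$ is the closest leader strictly above $X$. The leader of a ball is the closest leader among the ancestors of its top.

Let $Q$ be a ball of the call, with leader $X$. We say that $X$ \textbf{settles} $Q$ if there is a path of length at most $2\rho$ from $Q$ to a part $Y\in\bag(X)$ whose vertices, except possibly the last, lie in $\dom(X)$. In that case $Q$ and the path lie in $\dom(Y)$. By (D3), the end of the path is within $2\rho$ of a center of $Y$. All vertices of $Q$ are near this center, and we assign $Q$ to it.

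A ball whose top is a leader is settled, by a path with one vertex. We delete the leaders from $\mathcal{S}$ and recurse on each remaining component $\mathcal{S}'$, with the unsettled balls whose tops lie in $\mathcal{S}'$. Let $X'$ be the leader just above $\mathcal{S}'$. The bag of every part of $\mathcal{S}'$ contains a member of $\bag(X')\cap\mathcal{S}$, and this member is not in $\mathcal{S}'$. So $\mathcal{S}'$ has smaller width than $\mathcal{S}$. Hence the recursion has at most $w$ levels, and every ball is eventually settled.

\begin{claim}\label{clm:one}
Fix a call and a vertex $v$. The balls of the call that contain $v$ have at most $4w+2$ different leaders. Those that remain unsettled are all passed to the same recursive call.
\end{claim}
\begin{proof}
The tops of these balls are ancestors of the part containing $v$. So their leaders lie on one path of $\mathcal{T}$. Call them $X_0,X_1,\dots,X_p$, from the highest to the lowest. Take a ball containing $v$ with leader $X_0$. Inside it take a path $P$ of length at most $2\rho$ from $v$ to its top.

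This top is strictly above $X_i$ for each $i\ge1$, so $P$ starts in $\dom(X_i)$ and leaves it. Let $u_i$ be the first vertex of $P$ outside $\dom(X_i)$. By (D1), $u_i$ lies in a part $Y_i\in\bag(X_i)$. The portion of $P$ up to $u_i$ shows that $X_i$ settles every ball that contains $v$ and has leader $X_i$. So the unsettled balls containing $v$ all have leader $X_0$. Their tops lie on a path below $X_0$ with no leader between them, and hence in one component. This proves the second assertion.

Now let $1\le i<p$. The path $P$ lies in $\dom(X_0)$, so $Y_i$ is a descendant of $X_0$ and an ancestor of $X_i$. Thus $Y_i\in\bag(X_i)\cap\mathcal{S}$. By the choice of leaders, $Y_i$ is absent from the bag of the next leader on the way from $X_i$ to $X_{i+1}$. By (D1) it is absent from $\bag(X_{i+1})$. In particular $Y_i\ne Y_{i+1}$, so $u_{i+1}$ comes strictly before $u_i$ on $P$.

Let $P_i$ be the portion of $P$ from the predecessor of $u_{i+1}$ to $u_i$. It runs from $\dom(X_{i+1})$ to $Y_i$ inside $\dom(X_i)\cup Y_i\subseteq\dom(Y_i)$. By (D2) it is longer than $\rho/w$. Every edge of $P$ lies in at most two of the paths $P_i$. Hence $(p-1)\rho/w\le4\rho$, which gives $p+1\le4w+2$.
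\end{proof}

By Claim \ref{clm:one}, on each level of the recursion at most one call has balls containing $v$. So these balls are settled by at most $w(4w+2)$ leaders in all. A leader $X$ assigns them to centers of the at most $w$ parts of $\bag(X)$, and $v$ is near at most $13w$ centers of each part. Therefore $v$ lies in at most $w(4w+2)\cdot13w^2\le78w^4$ clusters.
\end{proof}

\section{Random Partitions and Embeddings}\label{sec:partition}
We first prove Theorem \ref{thm:partition}. That a cover of overlap $s$ yields a partition with loss $\mathcal{O}(\log s)$ is due to Conroy and Filtser \cite{CF}. We give a short argument with exponential clocks, in the style of \cite{BNS}.

\medskip
\begin{proof}
Apply Theorem \ref{thm:cover} with $\rho=\Delta/13$, and put $\kappa=\ln(s+1)$. For each cluster $K$ define
\[
g_K(u)=\min\Big\{1,\max\Big\{0,\frac{2\dist(u,V\setminus K)}{\rho}-1\Big\}\Big\},
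\qquad p_K(u)=e^{\kappa g_K(u)}-1,
\]
with $g_K=1$ if $K=V$. Every vertex $u$ has a cluster with $p_K(u)=s$, namely one containing $B(u,\rho)$. Draw independent exponential variables $\xi_K$ of mean one. Put $u$ in the class of the cluster that minimizes $\xi_K/p_K(u)$, where division by zero gives $\infty$. Each class is contained in its cluster and $12\rho<\Delta$, so the first property holds.

Let $r\le\rho/2$. Write $p_K^-$ and $p_K^+$ for the minimum and maximum of $p_K$ on $B(v,r)$, and put $M=\sum_Kp_K^+\ge s$. The whole ball goes to $K$ if $\xi_K/p_K^-<\xi_{K'}/p_{K'}^+$ for all $K'\ne K$. These events are disjoint, and the one for $K$ has probability at least $p_K^-/M$.

The function $g_K$ varies by at most $4r/\rho$ on the ball, so
\[
p_K^+-p_K^-\le\frac{4\kappa r}{\rho}(p_K^++1).
\]
If $p_K^+>0$, then some vertex of the ball is farther than $\rho/2$ from $V\setminus K$, and so $v\in K$. There are at most $s$ such clusters. Hence the ball is split with probability at most
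\[
\frac1M\sum_K(p_K^+-p_K^-)\le\frac{4\kappa r}{\rho}\cdot\frac{M+s}{M}\le\frac{8\kappa r}{\rho}.
\]
For $r>\rho/2$ the last expression exceeds one. So $\beta=104\kappa=\mathcal{O}(\log\tau)$ works.
\end{proof}

Following Rao \cite{Rao}, we turn the partition into a random function. Give each class an independent fair bit. If $u$ lies in a class $U$ with bit one, put $\varphi_\Delta(u)=\min\{\Delta,\dist(u,V\setminus U)\}$. Otherwise put $\varphi_\Delta(u)=0$. This function is non-negative and $1$-Lipschitz. If $xy$ is a demand with $\dist(x,y)\ge\Delta$, then $x$ and $y$ are in different classes, and $B(x,\Delta/2\beta)$ lies in one class with probability at least $1/2$. Therefore
\begin{equation}\label{eq:phi}
\Pr\Big[\varphi_\Delta(x)\ge\frac{\Delta}{2\beta}\ \text{ and }\ \varphi_\Delta(y)=0\Big]\ge\frac18,
\end{equation}
and the same holds with $x$ and $y$ exchanged. We regard a random function as a map from $V$ into the Hilbert space of square-integrable random variables, and combine such maps by orthogonal direct sums.

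The next lemma joins all the scales. It is the measured descent argument \cite{KLMN,Lee}, combined with Bourgain's embedding \cite{Bou}. We include the proof because our partitions separate only demand pairs.

\begin{lemma}\label{lem:glue}
There is a $1$-Lipschitz map $z$ from $V$ to a Hilbert space such that every demand $xy$ satisfies $\|z(x)-z(y)\|\ge\dist(x,y)/\mathcal{O}(\sqrt{\beta\log2k})$.
\end{lemma}
\begin{proof}
Let $T$ be the set of ends of demands, and let $N=\lfloor\log_2|T|\rfloor+1$. For $0\le i<N$, let $r_i(u)$ be the least $r$ with $|B(u,r)\cap T|\ge2^i$. Each $r_i$ is $1$-Lipschitz. Let $T_i$ contain each vertex of $T$ independently with probability $2^{-i-1}$. For $j\in\mathbb{Z}$ put $\theta_j(r)=\max\{0,\min\{r-2^j/12,\,2^j-r\}\}$. Define
\[
f_i(u)=\dist(u,T_i),\qquad h_{i,j}(u)=\min\{\varphi_{2^j}(u),\theta_j(r_i(u))\},
\]
with $f_i=0$ if $T_i$ is empty. All these functions are $1$-Lipschitz. For each $r$, at most four values of $j$ have $\theta_j(r)\ne0$. So the direct sum $z_0$ of all the $f_i$ and $h_{i,j}$ is $3\sqrt N$-Lipschitz.

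Fix a demand $xy$ with $L=\dist(x,y)>0$. Put $a_i=\min\{L/3,\max\{r_i(x),r_i(y)\}\}$ for $i<N$, and $a_N=L/3$. This sequence is non-decreasing and $a_0=0$. Let $g$ be the number of indices with $L/6\le a_i<L/3$.

Suppose $a_{i+1}>a_i$. One end, say $x$, has fewer than $2^{i+1}$ vertices of $T$ at distance less than $a_{i+1}$. The other end has at least $2^i$ vertices of $T$ within distance $a_i$. These two sets are disjoint. With probability at least $\frac14(1-e^{-1/2})>\frac1{12}$, the set $T_i$ misses the first and meets the second. Then $f_i(x)-f_i(y)\ge a_{i+1}-a_i$. Some $g+1$ of these increments add up to at least $L/6$, so the Cauchy--Schwarz inequality gives
\[
\sum_i\mathbb{E}(f_i(x)-f_i(y))^2\ge\frac{L^2}{432(g+1)}.
\]

Now choose $j$ with $2^j\le L<2^{j+1}$. For each of the $g$ indices above, one end, say $x$, has $L/6\le r_i(x)<L/3$. Then $\theta_j(r_i(x))\ge2^j/12\ge2^j/2\beta$. By (\ref{eq:phi}), with probability at least $1/8$ we have $h_{i,j}(x)\ge L/4\beta$ and $h_{i,j}(y)=0$. Altogether,
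\[
\|z_0(x)-z_0(y)\|^2\ge\frac{L^2}{432(g+1)}+\frac{gL^2}{128\beta^2}\ge\frac{L^2}{864\beta},
\]
where we use the first term if $g\le\beta$ and the second otherwise. Take $z=z_0/(3\sqrt N)$.
\end{proof}

\section{Putting Everything Together}\label{sec:final}
\begin{lemma}\label{lem:upper}
The upper bounds of Theorems \ref{thm:most}, \ref{thm:multicut} and \ref{thm:all} hold.
\end{lemma}
\begin{proof}
For Theorem \ref{thm:most}, assume the cut-condition and fix lengths $\ell$. Put $I=\lceil\log_2(1/\varepsilon)\rceil$, and let $z$ be the direct sum of the maps $\varphi_{2^{-j}}$ for $0\le j\le I$. It is $\sqrt{I+1}$-Lipschitz. Consider a demand $xy$ with $\delta=\min\{1,\dist(x,y)\}\ge\varepsilon$. One of these scales lies in $(\delta/2,\delta]$, so (\ref{eq:phi}) gives $\|z(x)-z(y)\|\ge\delta/12\beta$. By the third part of Lemma \ref{lem:dual},
\[
\sum_{xy\in D}d(xy)\min\{1,\dist(x,y)\}\le12\beta\sqrt{I+1}\;c\cdot\ell+\varepsilon\sum_{xy\in D}d(xy).
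\]
The second part now gives $\alpha_\varepsilon\le12\beta\sqrt{I+1}$. For Theorem \ref{thm:all}, argue in the same way with $\varepsilon=0$ and the map of Lemma \ref{lem:glue}.

For Theorem \ref{thm:multicut}, take optimal lengths in the first part of Lemma \ref{lem:dual}, and apply Theorem \ref{thm:partition} with $\Delta=1$. The edges between different classes form a multicut. An edge $uv$ lies in $B(u,\ell(uv))$, so it is cut with probability at most $\beta\ell(uv)$. The expected capacity is thus at most $\beta$ times the maximum flow.

The construction uses polynomially many computations of shortest paths, blocks and minimum vertex cuts. It does not need to know $\tau$. We run it with the guesses $2,3,\dots$ in place of $\tau$, and move to the next guess if a core step finds $m$ disjoint demands with a linked union. By the proof of Claim \ref{clm:valid}, this happens only when the guess is smaller than $\tau$.
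\end{proof}

For the lower bounds we place the expander instance of \cite{LR,GVY} on a demand clique.

\begin{lemma}\label{lem:lower}
Every pair has $\gamma(G,H)=\Omega(\log\tau)$, and $\alpha_\varepsilon(G,H)=\Omega(\log\tau)$ for all $0\le\varepsilon\le1/2$.
\end{lemma}
\begin{proof}
A single unit demand, with unit capacities on one path between its ends and zero elsewhere, shows that $\gamma\ge1$ and $\alpha_\varepsilon\ge1/2$. So assume that $\tau$ is large. Let $n\in\{\tau-1,\tau\}$ be even, and take a demand clique $B_1,\dots,B_n$. Let $\Gamma$ be a $3$-regular graph on $\{1,\dots,n\}$ in which at least $\eta|S|$ edges leave every set $S$ with $|S|\le n/2$. Here $\eta\in(0,1]$ is a universal constant.

Call $i$ and $j$ far if their distance in $\Gamma$ is at least $R=\lfloor\log_2n\rfloor-2$. Fewer than $n/2$ vertices are not far from a given vertex, so there are at least $n^2/4$ far pairs. Let $D'$ contain one demand between $B_i$ and $B_j$ for each far pair. Give capacity $n$ to the edges inside each $B_i$, capacity one to one edge between $B_i$ and $B_j$ for each $ij\in E(\Gamma)$, and capacity zero to all other edges. Every flow path for $D'$ uses at least $R$ unit edges. So a flow of congestion $\lambda$ has total value at most $3\lambda n/2R$.

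A multicut that contains an edge inside some $B_i$ has capacity at least $n$. Any other multicut breaks $\Gamma$ into components that contain no far pair, and so have fewer than $n/2$ vertices each. Its capacity is then at least $\eta n/2$. Hence $\gamma\ge\eta R/3$.

Now give each member of $D'$ demand $\eta/n$, and the other members of $D$ demand zero. The total demand lies between $\eta n/4$ and $n$. A cut that splits some $B_i$ has capacity at least $n$. Any other cut induces a cut of $\Gamma$; if $S$ is its smaller side, the cut has capacity at least $\eta|S|$ and separates at most $\eta|S|$ demand. So the cut-condition holds. Routing half of the demand requires $3\lambda n/2R\ge\eta n/8$, and therefore $\alpha_\varepsilon\ge\eta R/12$.
\end{proof}

Lemmas \ref{lem:upper} and \ref{lem:lower} prove Theorems \ref{thm:most}, \ref{thm:multicut} and \ref{thm:all}.

\section{Conclusions}
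We determined, up to constant factors and for every pair $(G,H)$, the multicut gap and the congestion needed to route all but a fixed fraction of the demand under the cut-condition. Both are $\Theta(\log\tau)$.

Two questions remain. The first is whether $\alpha_0(G,H)$ is bounded by a function of $\tau$. We conjecture that it is. This would extend the GNRS conjecture from graphs to pairs, and by Lemma \ref{lem:lower} it would describe exactly the classes of pairs with bounded flow-cut gap. The second concerns integral flows. Chekuri, Shepherd and Weibel \cite{CSW} conjectured that the integral and fractional flow-cut gaps of every pair agree up to a constant factor. Since $\tau\le2^{\mathcal{O}(\alpha_0)}$, it would be enough to round fractional flows with a constant multiplicative loss and an additive loss of $\mathcal{O}(\log\tau)$ on each edge.

\end{document}
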